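\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\acl}{\mathrm{acl}}
\newcommand{\dcl}{\mathrm{dcl}}
\newcommand{\eq}{\mathrm{eq}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Kind}{\mathbf{K}_{\mathrm{ind}}}
\newcommand{\step}[1]{\par\smallskip\noindent$(*)_{#1}$\ }

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{notation}[theorem]{Notation}
\newtheorem*{ntheorem}{Theorem}

\begin{document}

\title[Reconstruction without the Small Index Property]{Reconstructing Structures up to Bi-Definability without the Small Index Property}
\author{Claude}
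\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ and $N$ be countable $\aleph_0$-categorical structures with no algebraicity. We prove that every abstract isomorphism $\Aut(M)\cong\Aut(N)$ is induced by a bijection $M\to N$, provided that $M$ has a simple theory, or has a stationary independence relation, or is a generic expansion of such a structure by linear orders. No small index property is assumed, and in this class it can fail. The proof shows that for these structures, with or without algebraicity, every subgroup of small index contains the pointwise stabilizer of $\acl^{\eq}(A)$ for some finite $A$. As a consequence, the small index property and automatic continuity hold for all $G$-finite $\aleph_0$-categorical simple structures, among them the generic tournament, and also for the ordered random graph and the random permutation.
\end{abstract}

\maketitle

\section{Introduction}

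The reconstruction problem asks how much of a countable structure can be read off from its automorphism group, taken as an abstract group. For $\aleph_0$-categorical structures, recovering the topology of the group determines the structure up to bi-interpretability, and recovering the action determines it up to bi-definability. Call an isomorphism $\pi:\Aut(M)\to\Aut(N)$ \emph{spatial} if there is a bijection $f:M\to N$ with $\pi(g)=fgf^{-1}$ for all $g$.

Recall that $M$ has the \emph{small index property} (SIP) if every subgroup of $\Aut(M)$ of index less than $2^{\aleph_0}$ is open. It has the \emph{strong} small index property (SSIP) if every such subgroup lies between the pointwise and the setwise stabilizer of a finite set. The two general criteria for recovering the action are the following.

\begin{ntheorem}[Rubin \cite{rubin}] Let $M$ and $N$ be countable $\aleph_0$-categorical structures with no algebraicity, where $M$ has a weak $\forall\exists$-interpretation. If $\Aut(M)\cong\Aut(N)$, then $M$ and $N$ are bi-definable.
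\end{ntheorem}

\begin{ntheorem}[Paolini and Shelah \cite{PS}] Suppose that each of the countable structures $M$ and $N$ has the SSIP, has $\acl(A)$ finite for finite $A$, and has $\acl(\{a\})=\{a\}$ for all $a$. Then every isomorphism $\Aut(M)\to\Aut(N)$ is spatial.
\end{ntheorem}

Both criteria rest on a property of the group which has to be established separately. It is an open problem whether \emph{every} isomorphism between automorphism groups of $\aleph_0$-categorical structures with no algebraicity is spatial (see the introduction of \cite{MP}). We do not solve this problem in full. We solve it whenever one of the two structures lies in a class $\Kind$ which is defined by a notion of independence (Definition~\ref{def_class}). This class contains:
\begin{enumerate}[(a)]
\item every countable $\aleph_0$-categorical structure with a simple theory;
\item every countable $\aleph_0$-categorical structure with a stationary independence relation in the sense of Tent and Ziegler \cite{TZ}, or a local one;
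\item the generic expansion by finitely many linear orders of any structure with no algebraicity that is simple or has a stationary independence relation.
\end{enumerate}

\begin{theorem}\label{main} Let $M$ and $N$ be countably infinite structures satisfying one of the following conditions.
\begin{enumerate}[(1)]
\item Both are $\aleph_0$-categorical with no algebraicity, and $M\in\Kind$.
\item Both have no algebraicity, and $M$ has the SIP.
\item In both, $\acl(\{a\})=\{a\}$ for all $a$, and every open subgroup of the automorphism group lies between the pointwise and the setwise stabilizer of a finite set; and $M$ has the SIP.
\end{enumerate}
Then every isomorphism $\Aut(M)\to\Aut(N)$ is spatial.
\end{theorem}

\begin{corollary}\label{cor_bidef} Let $M$ and $N$ be countable $\aleph_0$-categorical structures with no algebraicity, one of which is in $\Kind$ (for instance, is simple). Then $\Aut(M)\cong\Aut(N)$ as abstract groups if and only if $M$ and $N$ are bi-definable.
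\end{corollary}

The substance of Theorem~\ref{main} is case (1). It applies to structures without the SIP, such as the Cherlin--Hrushovski structure, which is simple; that particular example was treated in \cite{BM} by Rubin's method. Cases (2) and (3) are short. Case (3) contains the theorem of Paolini and Shelah, and drops their local finiteness assumption. For $\aleph_0$-categorical structures, case (2) is known from \cite{lascar91,rubin} (see also \cite{NP}), and the setting of case (3) was studied in \cite{paolini}.

Case (1) depends on the next theorem, in which algebraicity is allowed.

\begin{theorem}\label{almost_sip} Let $M\in\Kind$ and $G=\Aut(M)$. Suppose that $W\subseteq G$ is either a subgroup of index less than $2^{\aleph_0}$, or the preimage of a neighbourhood of $1$ under a homomorphism from $G$ to a separable topological group. Then $W$ contains the pointwise stabilizer of $\acl^{\eq}(A)$ for some finite $A\subseteq M$.
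\end{theorem}

Call $M$ \emph{$G$-finite} if all these stabilizers are open. Say that $M$ has \emph{automatic continuity} if every homomorphism from $\Aut(M)$ to a separable topological group is continuous.

\begin{corollary}\label{cor_sip} The following countable $\aleph_0$-categorical structures have the SIP and automatic continuity:
\begin{enumerate}[(1)]
\item all $G$-finite simple structures, for example the generic tournament;
\item all structures with a stationary independence relation, or a local one;
\item the expansions in \textup{(c)} of $G$-finite structures, for example the ordered random graph, the ordered Henson graphs and the random permutation.
\end{enumerate}
\end{corollary}

The SIP was known for $\aleph_0$-stable $\aleph_0$-categorical structures and the random graph \cite{HHLS}, and for many free amalgamation classes \cite{herwig}. Those proofs extend partial automorphisms to automorphisms of finite structures, which we never do. The generic tournament and the generic poset are recorded as open cases in \cite{BM}. The poset, which falls under Corollary~\ref{cor_sip}(2), was recently settled by Lupini \cite{lupini}. We know that preprint only through \cite{XY}, and so cannot compare the methods.

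Our main tool is a \emph{frame}: an Ehrenfeucht--Mostowski action of $\Aut(\Q,<)$ on $M$ in which each finite set of rationals spans an algebraic closure of a finite set, and different spans are independent. We show that, in a suitable refinement of the topology, a product of six translates of this copy of $\Aut(\Q,<)$ is non-meagre. The theorems of Truss \cite{truss} and of Rosendal and Solecki \cite{RS} on $\Aut(\Q,<)$ then pass to $\Aut(M)$. The use of independence and Baire category to control products of automorphisms comes from Lascar \cite{lascar92} and from \cite{TZ}. Building group actions out of independent amalgams is in the spirit of M\"uller \cite{mueller}.

\section{Independence Relations and Frames}

In this section we define $\Kind$ and construct frames. Throughout, $M$ is a countably infinite $\aleph_0$-categorical structure. We write $G_{(A)}$ and $G_{\{A\}}$ for pointwise and setwise stabilizers.

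\begin{notation} A \emph{closed set} is a set $\acl^{\eq}(F)$ with $F\subseteq M$ finite. The letters $A,B,C,D$ denote closed sets, and $AB$ is the least closed set containing $A\cup B$. We let $L=\Aut(\Q,<)$, and $R,S,T$ denote finite subsets of $\Q$.
\end{notation}

There are countably many closed sets. Each closed set $A$ is the closure of the finite set $A\cap M$.

\begin{fact}\label{fact_closed} Every type of a finite tuple over a closed set is realized in $M^{\eq}$. Every elementary map between closed sets extends to an automorphism of $M$.
\end{fact}

Indeed, by $\aleph_0$-categoricity the types over $\acl^{\eq}(F)$ in a given sort are the classes of a single finite $F$-definable equivalence relation. The second statement follows by back-and-forth.

\begin{fact}\label{fact_L}
\begin{enumerate}[(1)]
\item Every subgroup of $L$ of index less than $2^{\aleph_0}$ contains some $L_{(S)}$ \cite{truss}.
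\item Every homomorphism from $L$ to a separable topological group is continuous \cite{RS}.
\item Every continuous action of $L$ on a non-empty compact Hausdorff space has a fixed point \cite{pestov}.
\end{enumerate}
\end{fact}

By (1) and (3), $L$ has no proper subgroup of finite index. Hence neither has $L_{(S)}\cong L^{|S|+1}$.

\begin{definition}\label{def_ind} Let $G$ be a closed subgroup of $\Aut(M)$. An \emph{independence relation for $G$} is a $G$-invariant ternary relation $A\perp_C B$ on closed sets, equivalent to $AC\perp_C BC$, with the following properties.
\begin{enumerate}[(I1)]
\item If $C\subseteq B\subseteq B'$, then $A\perp_C B'$ iff $A\perp_C B$ and $A\perp_B B'$. If $C\subseteq A\subseteq A'$, then $A'\perp_C B$ iff $A\perp_C B$ and $A'\perp_A B$.
\item If $A\perp_C B$, then $A\cap B\cap M\subseteq C$.
\item For all $A,B,C$ there is $g\in G_{(C)}$ with $gA\perp_C B$.
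\item Let $C\subseteq A,B,B'$ and $h\in G_{(C)}$. Suppose that $B\perp_C B'$, $A\perp_C B$ and $hA\perp_C B'$. Then there are $u\in G_{(B)}$ and $u'\in G_{(B')}$ such that $u$ and $u'h$ agree on $A$, and $uA\perp_C BB'$.
\end{enumerate}
It is \emph{symmetric} if $A\perp_C B$ implies $B\perp_C A$.
\end{definition}

Suppose that $M$ has no algebraicity. Linear orders $<_1,\dots,<_n$ on $M$ are \emph{generic} if, for every finite $F\subseteq M$, every orbit of $\Aut(M)_{(F)}$ on $M\setminus F$ meets every set $I_1\cap\dots\cap I_n$, where $I_i$ is one of the $|F|+1$ open $<_i$-intervals determined by $F$. The resulting \emph{generic expansion} is the usual free superposition of $M$ with $n$ copies of $(\Q,<)$. It is unique up to isomorphism, it is $\aleph_0$-categorical, and it has no algebraicity.

\begin{definition}\label{def_class} The class $\Kind$ consists of:
\begin{enumerate}[(1)]
\item the countably infinite $\aleph_0$-categorical structures $M$ such that, after naming finitely many elements, there is a symmetric independence relation for $\Aut(M)$;
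\item the generic expansions of those countably infinite $\aleph_0$-categorical $M$ with no algebraicity for which there is a symmetric independence relation for $\Aut(M)$.
\end{enumerate}
\end{definition}

A \emph{stationary independence relation} \cite{TZ} is an invariant symmetric relation on finite subsets of $M$ that satisfies monotonicity, transitivity, existence and stationarity. Stationarity says that a type over $F$ has only one independent extension to each finite superset of $F$. A \emph{local} one is defined only over non-empty bases; it becomes a stationary independence relation once a point is named.

\begin{lemma}\label{examples} If $M$ is simple, or has a stationary independence relation, then there is a symmetric independence relation for $\Aut(M)$. In the second case $\acl^{\eq}(F)=\dcl^{\eq}(F)$ for all finite $F\subseteq M$.
\end{lemma}

\begin{proof} If $M$ is simple, take non-forking. Symmetry and (I1)--(I3) are standard \cite{KP}, and Fact~\ref{fact_closed} brings the required realizations into $M^{\eq}$.

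For (I4) we use the independence theorem \cite{KP}: if $B\perp_F B'$, and $\bar a\perp_F B$ and $\bar a'\perp_F B'$ have the same Lascar strong type over $F$, then $\mathrm{tp}(\bar a/FB)\cup\mathrm{tp}(\bar a'/FB')$ has a realization independent from $BB'$ over $F$. For finite $F$ and finite tuples, equality of Lascar strong types is a bounded $F$-invariant equivalence relation. By $\aleph_0$-categoricity it is definable and finite, so it follows from equality of types over $\acl^{\eq}(F)$. Apply the theorem with $F=C\cap M$ to $\bar a$ and $h\bar a$, for each finite tuple $\bar a$ from $A$ containing $A\cap M$. Compactness and Fact~\ref{fact_closed} give (I4).

Now let $M$ have a stationary independence relation. Let $E$ be an $F$-definable finite equivalence relation on an orbit $O$ of $\Aut(M)_{(F)}$ on tuples. Let $F'$ be a finite set containing a representative of each class, and let $g\in\Aut(M)_{(F)}$. Choose $\bar a\in O$ independent from $F'\cup gF'$ over $F$. By stationarity $\bar a$ and $g^{-1}\bar a$ have the same type over $F\cup F'$, so they are $E$-equivalent. The class of $\bar a$ is determined by its type over $F\cup F'$, so it does not depend on $g$. Thus $E$ has a single class, which proves $\acl^{\eq}(F)=\dcl^{\eq}(F)$.

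Define $\perp$ on closed sets through their intersections with $M$. By existence and stationarity, independence is unaffected by passing to definable closures, and an element independent from itself over $F$ is definable over $F$. This gives (I1)--(I3). For (I4), choose $g\in\Aut(M)_{(C)}$ with $gA\perp_C BB'$ and apply stationarity over $B$ and over $B'$.
\end{proof}

\begin{definition}\label{def_frame} Let $\perp$ be a symmetric independence relation for $\Aut(M)$. A \emph{frame} is a homomorphism $\rho:L\to\Aut(M)$ together with closed sets $X_S$, for finite $S\subseteq\Q$, such that:
\begin{enumerate}[(F1)]
\item $X_R\subseteq X_S$ for $R\subseteq S$, $\rho(l)X_S=X_{lS}$, and $\rho(L_{(S)})$ fixes $X_S$ pointwise;
\item $X_R\perp_{X_{R\cap S}}X_S$ for all $R,S$.
\end{enumerate}
It has \emph{rank $\leq m$} if each $X_R$ is the closure of the $X_T$ with $T\subseteq R$ and $|T|\leq m$. It is \emph{full} if the $X_S$ cover $M$.
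\end{definition}

\begin{lemma}\label{extension} Let $(\rho,X)$ be a frame of rank $\leq m-1$, let $|S|=m$, and let $B\supseteq X_S$ be closed. Then there is a frame $(\rho',Y)$ of rank $\leq m$ such that $Y_S=B$, $Y_R=X_R$ for $R\subsetneq S$, and $\rho'(l)$ agrees with $\rho(l)$ on $X_R$ whenever $R\cup lR\subseteq S$.
\end{lemma}

\begin{proof} For each $m$-element set $T$ fix $l_T\in L$ with $l_TS=T$. By (F1), the restriction of $\rho(l_T)$ to $X_S$ does not depend on this choice. Take variables $x_c$ for $c\in\bigcup_R X_R$, and $y_{T,b}$ for $|T|=m$ and $b\in B$. Let $L$ act on them by $lx_c=x_{\rho(l)c}$ and $ly_{T,b}=y_{lT,b}$. Every variable has an open stabilizer.

Given values for the variables, let $Y_R$ be the algebraic closure of the $x_c$ with $c\in X_R$ and the $y_{T,b}$ with $T\subseteq R$. Let $\Sigma$ say that:
\begin{enumerate}[(i)]
\item the map $c\mapsto x_c$ is elementary, and so is each map $b\mapsto y_{T,b}$;
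\item $y_{T,b}=x_{\rho(l_T)b}$ for $b\in X_S$;
\item $Y_R\perp_{Y_{R\cap R'}}Y_{R'}$ for all $R,R'$.
\end{enumerate}
Each condition in (iii) depends only on the type of a finite tuple, so it is expressed by a formula. Hence $\Sigma$ is an $L$-invariant set of formulas.

\step{1} $\Sigma$ is finitely satisfiable in $M^{\eq}$.

\noindent Fix a finite $P\subseteq\Q$, and list its $m$-element subsets. Put $x_c=c$. Using (I3), choose successively $g_T\in\Aut(M)_{(X_T)}$ so that $B_T=g_T\rho(l_T)B$ is independent over $X_T$ from the closure of $X_P$ and the earlier $B_{T'}$. Put $y_{T,b}=g_T\rho(l_T)b$. Then (i) and (ii) hold.

To check (iii) for $R,R'\subseteq P$, start from $X_R\perp_{X_{R\cap R'}}X_{R'}$ and adjoin the sets $B_T$ in order. Suppose that $A\perp_C A'$ has been reached, with $C\subseteq A,A'$. We know that $B_T\perp_{X_T}AA'$. If $T\subseteq R$, then $X_T\subseteq A$, so (I1) gives $B_T\perp_A A'$ and then $AB_T\perp_C A'$. If moreover $T\subseteq R'$, then (I1) gives $AB_T\perp_{CB_T}A'B_T$. The case $T\subseteq R'$, $T\not\subseteq R$ is symmetric, and the other $T$ are skipped. This proves $(*)_1$.

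\smallskip
Expand $M^{\eq}$ by Skolem functions in a countable language. The complete types of the expansion that contain $\Sigma$ form a non-empty compact space, on which $L$ acts continuously. By Fact~\ref{fact_L}(3) there is a fixed type. Then $L$ acts on the Skolem hull of a realization of this type, permuting the values as it permutes the variables.

This hull is a countable model of $\mathrm{Th}(M^{\eq})$. By Fact~\ref{fact_closed} we can identify it with $M^{\eq}$ in such a way that $y_{S,b}=b$ for all $b\in B$. Let $\rho'$ be the resulting action. The group $\rho'(L_{(R)})$ fixes pointwise the Skolem hull of the generators of $Y_R$, and therefore fixes $Y_R$ pointwise. So $(\rho',Y)$ is a frame, of rank $\leq m$. Finally $x_c=c$ for $c\in X_S$ by (ii), which gives the remaining assertions.
\end{proof}

\begin{proposition}\label{full_frame} If there is a symmetric independence relation for $\Aut(M)$, then there is a full frame.
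\end{proposition}

\begin{proof} Enumerate $M=\{a_1,a_2,\dots\}$. Let $S_m$ be the set of the first $m$ rationals in some enumeration of $\Q$. Start with the trivial action $\rho_0$ and $X^0_R=\acl^{\eq}(\emptyset)$. Obtain $(\rho_m,X^m)$ from $(\rho_{m-1},X^{m-1})$ by Lemma~\ref{extension}, applied to $S_m$ and any closed set $B_m\supseteq X^{m-1}_{S_m}$ containing $a_m$.

If $R\cup lR\subseteq S_m$, then neither $X^m_R$ nor the restriction of $\rho_m(l)$ to it changes after stage $m$. Let $X_R$ and $\rho(l)$ be given by these eventual values. Since the $X_R$ cover $M^{\eq}$, each $\rho(l)$ is an automorphism of $M$. Each instance of (F1), (F2) or $\rho(ll')c=\rho(l)\rho(l')c$ involves only finitely many rationals, so it holds in the limit.
\end{proof}

The next section uses only the following property of frames.

\begin{definition}\label{def_anchor} Let $\perp$ be an independence relation for $G$. A subgroup $V\leq G$ is \emph{anchored at $C$} if it fixes $C$ pointwise and, for all $A$ and $B$, some $v\in V$ satisfies $vA\perp_C B$. We call $(G,\perp)$ \emph{framed} if there are a homomorphism $\rho:L\to G$ and closed sets $X_S$, increasing with $S$ and covering $M$, such that each $\rho(L_{(S)})$ is anchored at $X_S$.
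\end{definition}

\begin{proposition}\label{framed} Let $\perp$ be a symmetric independence relation for $\Aut(M)$.
\begin{enumerate}[(1)]
\item $(\Aut(M),\perp)$ is framed.
\item If $M$ has no algebraicity and $M^*=(M,<_1,\dots,<_n)$ is a generic expansion, then there is an independence relation $\perp^*$ for $\Aut(M^*)$, on the closed sets of $M$, such that $(\Aut(M^*),\perp^*)$ is framed.
\end{enumerate}
\end{proposition}

\begin{proof} For (1), take a full frame. Given $S$, $A$ and $B$, choose $R\supseteq S$ with $AB\subseteq X_R$, and $l\in L_{(S)}$ with $lR\cap R=S$. By (F2) and (I1), $\rho(l)A\perp_{X_S}B$.

We prove (2). Write $A\prec_C B$ if, whenever $a\in A\cap M$, $b\in B\cap M$ and $b\leq_i a$, there is $c\in C\cap M$ with $b\leq_i c\leq_i a$. Let $A\perp^*_C B$ mean that $A\perp_C B$ and $A\prec_C B$.

\step{1} $\perp^*$ is an independence relation for $\Aut(M^*)$.

\noindent Since $AB\cap M=(A\cup B)\cap M$, all the axioms except (I3) and (I4) are immediate.

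An orbit of $\Aut(M)_{(B)}$ on $M\setminus B$ is infinite, and is definable over $B\cap M$ together with any one of its points. So, by genericity, it meets every intersection of intervals determined by $B\cap M$. This has two consequences. First, by back-and-forth, an elementary map between closed sets of $M$ that preserves the orders extends to an automorphism of $M^*$. Second, suppose that $C\subseteq A,B$, that $g\in\Aut(M)_{(C)}$, and that $gA\perp_C B$. By (I2) we can place the points of $(gA\setminus C)\cap M$ one at a time, and obtain $w\in\Aut(M)_{(B)}$ such that $wg$ preserves the orders on $A$ and $wgA\prec_C B$. Together these give (I3).

For (I4), take $u,u'$ from (I4) for $\perp$. Choose $w\in\Aut(M)_{(BB')}$ such that $wu$ preserves the orders on $A$ and $wuA\prec_C BB'$. The condition $A\prec_C B$ determines the orders on $A\cup B$ from those on $A$ and on $B$. Hence $wu$ preserves the orders on $AB$, and likewise $wu'$ preserves them on $(hA)B'$. Extend these two restrictions to automorphisms of $M^*$. This proves $(*)_1$.

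\smallskip
Let $Z$ be the set of non-empty sequences $(t_1,\dots,t_k)$, other than $(-\infty)$, in which $t_1,\dots,t_{k-1}$ are distinct rationals and $t_k\in\Q\cup\{-\infty\}$. Order $Z\cup\{(-\infty)\}$ lexicographically, placing each sequence \emph{above} its proper extensions. The \emph{support} of a sequence is its set of rational entries. Let $Z_R$ be the finite set of elements of $Z$ with support contained in $R$. The group $L$ acts on $Z$ preserving the order. The definition of the order gives at once:

\step{2} If $x=(\bar s,t,\dots)\in Z$ and $r<t$, then $(\bar s,r)<x$, and every $y\in Z$ with $(\bar s,r)<y\leq x$ has a rational entry in $(r,t]$.

\step{3} There are a full frame $(\rho,X)$ and $L$-equivariant bijections $\sigma_1,\dots,\sigma_n:M\to Z$, each mapping $X_R\cap M$ onto $Z_R$ for all $R$, such that the orders pulled back along the $\sigma_i$ are generic.

\noindent We repeat the construction of Proposition~\ref{full_frame}. By (F2) and (I2), each point of $M$ in a frame has a \emph{support}, namely the least $R$ such that it lies in $X_R$. Since $X^{m-1}$ has rank $\leq m-1$ and $M$ has no algebraicity, the points of the final frame with support $S_m$ are exactly those of $(B_m\setminus X^{m-1}_{S_m})\cap M$. Choose $B_m$ so that there are as many of them as there are elements of $Z$ with support $S_m$; this number is at least $3$. Let each $\sigma_i$ be a bijection between these two finite sets. These choices extend uniquely to equivariant bijections $M\to Z$, and the values on $X_{S_m}\cap M$ are known at stage $m$.

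Genericity consists of countably many tasks. Each is given by a finite $F\subseteq M$, a point $a\notin F$, and an interval $I_i$ of $F$ in each order. Let $(\bar s_i,r_i)$ be the $\sigma_i$-image of the lower endpoint of $I_i$, or $(-\infty)$ if there is none. Choose a rational $t_i>r_i$ such that $(r_i,t_i]$ contains no entry of any member of $\sigma_iF$. For all large $m$, some $z_i\in Z$ extending $(\bar s_i,t_i)$ has support $S_m$, and by $(*)_2$ it lies in the required interval. At such a stage we can put into $B_m$ a new point $a'$ from the $\Aut(M)_{(F)}$-orbit of $a$, and set $\sigma_i(a')=z_i$ for all $i$. Treating at each stage the first task that is ready and not yet treated proves $(*)_3$.

\smallskip
By uniqueness we may assume that $M^*$ is the expansion given by $(*)_3$, so that $\rho(L)\leq\Aut(M^*)$. Let $S\subseteq R$. For $t\in\Q\setminus S$, let $t^-$ be the largest element of $S\cup\{-\infty\}$ below $t$. Choose $l\in L_{(S)}$ such that $R\cap(t^-,t]=\emptyset$ for all $t\in lR\setminus S$. Then $lR\cap R=S$, so $X_{lR}\perp_{X_S}X_R$.

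Suppose that $x\in Z_{lR}\setminus Z_S$ and $y\in Z_R$, with $y\leq x$. Write $x=(\bar s,t,\dots)$, where $t$ is the first rational entry outside $S$. By $(*)_2$ we have $y\leq(\bar s,t^-)<x$, and so $(\bar s,t^-)\in Z_S$. Hence $X_{lR}\prec_{X_S}X_R$. Thus $\rho(L_{(S)})$ is anchored at $X_S$ with respect to $\perp^*$.
\end{proof}

\section{Subgroups of Small Index}

In this section we prove Theorem~\ref{almost_sip} and Corollary~\ref{cor_sip}.

\begin{hypothesis}\label{hyp} The group $G$ is a closed subgroup of $\Aut(M)$, the pair $(G,\perp)$ is framed by $\rho$ and $(X_S)$, and $\Lambda_0\subseteq G$ is a countable set.
\end{hypothesis}

The subgroups $G_{(C)}$ need not be open, so we pass to a Polish group in which they are. Choose a countable subgroup $\Lambda\leq G$ that contains $\Lambda_0$, the image under $\rho$ of a countable dense subgroup of $L$, and witnesses for all instances of (I3), and of (I4) with $h\in\Lambda$. Put
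$$H=\{g\in G:\text{ on each closed set, $g$ agrees with some element of }\Lambda\}.$$

\begin{lemma}\label{polish} The set $H$ is a subgroup of $G$, and it is a Polish group with the $H_{(C)}$ as a neighbourhood basis at $1$. Axioms (I3) and (I4) hold for $H$, and $\rho$ maps $L$ continuously into $H$.
\end{lemma}

\begin{proof} Automorphisms permute the closed sets, so $H$ is a subgroup. It acts faithfully, by composition, on the countable set of restrictions of elements of $\Lambda$ to closed sets, and this action induces the stated topology. Suppose that $h_k\in H$, and that $h_k$ and $h_k^{-1}$ are eventually constant on each closed set. Then the $h_k$ converge in $G$, and the limit is in $H$. So $H$ is Polish.

Axiom (I4) involves only the restriction of $h$ to $A$, so the choice of $\Lambda$ gives (I3) and (I4). The last assertion holds because every closed set lies in some $X_S$, which $\rho(L_{(S)})$ fixes pointwise.
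\end{proof}

\begin{lemma}\label{dense} Let $V_1,\dots,V_6\leq H$ be anchored at $C_1,\dots,C_6\supseteq D$ respectively, and suppose that
$$C_1\perp_D C_2,\qquad C_3\perp_D C_4,\qquad C_6\perp_D C_5.$$
Let $B\supseteq C_1\cdots C_6$ and $U=H_{(B)}$. Then $V_6V_5UV_4UV_3UV_2V_1$ is dense in $H_{(D)}$.
\end{lemma}

\begin{proof} We begin with two observations.

\step{1} For every $A$ there are $a\in V_2V_1$ and $a'\in V_5V_6$ with $aA\perp_D B$ and $a'A\perp_D B$.

\noindent Choose $v_1\in V_1$ with $v_1A\perp_{C_1}C_2$. Since $C_1\perp_D C_2$, (I1) gives $v_1A\perp_D C_2$. Choose $v_2\in V_2$ with $v_2v_1A\perp_{C_2}B$. As $v_2$ fixes $C_2$ pointwise, also $v_2v_1A\perp_D C_2$. So $v_2v_1A\perp_D B$. The other half is the same.

\step{2} Let $V$ be anchored at $C\subseteq B$, and let $h\in H_{(C)}$. If $A\perp_C B$ and $hA\perp_C B$, then $h$ agrees on $A$ with an element of $UVU$.

\noindent We may assume that $C\subseteq A$. Choose $v\in V$ with $vB\perp_C B$. Then $B\perp_C v^{-1}B$ and $v^{-1}hA\perp_C v^{-1}B$. By (I4) there are $u\in U$ and $u'\in v^{-1}Uv$ such that $u$ and $u'v^{-1}h$ agree on $A$. So $h$ agrees on $A$ with $(vu'^{-1}v^{-1})vu\in UVU$.

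\smallskip
Now let $h\in H_{(D)}$ and $A\supseteq D$. By $(*)_1$, choose $a\in V_2V_1$ and $a'\in V_5V_6$ with $aA\perp_D B$ and $a'hA\perp_D B$. Put $A'=aA$ and $k=a'ha^{-1}$.

We have $A'\perp_D C_3$ and $kA'\perp_D C_4$. By (I4) there are $u_3\in H_{(C_3)}$ and $u_4\in H_{(C_4)}$ such that $u_3$ and $u_4k$ agree on $A'$, and $A''=u_3A'$ satisfies $A''\perp_D C_3C_4$. By (I3) and (I1), after composing $u_3$ and $u_4$ with a common element of $H_{(C_3C_4)}$, we may assume that $A''\perp_D B$.

The sets $A'$, $A''$ and $kA'$ are now independent from $B$ over $D$, and hence over $C_3$ and over $C_4$. By $(*)_2$, $u_3$ agrees on $A'$ with an element of $UV_3U$, and $u_4^{-1}$ agrees on $A''$ with an element of $UV_4U$. So $k$ agrees on $A'$ with an element of $UV_4UV_3U$. Therefore $h=a'^{-1}ka$ agrees on $A$ with an element of the given product.
\end{proof}

For $\bar g\in H^5$ and $\bar l\in L^6$, put
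$$w(\bar g,\bar l)=\rho(l_6)\,g_5\,\rho(l_5)\,g_4\cdots g_1\,\rho(l_1).$$

\begin{proposition}\label{nonmeagre} There is $\bar g\in H^5$ such that $\{w(\bar g,\bar l):\bar l\in L^6\}$ is non-meagre in $H$.
\end{proposition}

\begin{proof} Define the continuous map $\mu:H^5\times L^6\to H^5\times H$ by $\mu(\bar g,\bar l)=(\bar g,w(\bar g,\bar l))$. We show that $\mu(O)$ is somewhere dense for every non-empty open set $O$. It follows that closed nowhere dense sets have nowhere dense preimages, so the image of $\mu$ is non-meagre. This image is analytic, so the Kuratowski--Ulam theorem then provides $\bar g$.

Fix $(\bar g^0,\bar l)\in O$. For $\bar g\in H^5$, put $p_1=1$ and $p_{j+1}=g_j\rho(l_j)p_j$. Write $p_j^0$ for the values at $\bar g^0$. Cancelling consecutive terms gives:

\step{1} If $g_j'=t_jg_j$ and $l_j'=l_js_j$, then
$$w(\bar g',\bar l')=w(\bar g,\bar l)\,v_6u_5v_5\cdots u_1v_1,$$
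where $v_j=p_j^{-1}\rho(s_j)p_j$ and $u_j=p_{j+1}^{-1}t_jp_{j+1}$.

\smallskip
For a closed set $D$, let $P_0$ be the open set of those $\bar g$ such that each $g_j$ agrees with $g^0_j$ on $\rho(l_j)p_j^0D$. Choose $D$ and then $S_1,\dots,S_6$ so large that
$$P_0\times\prod_j l_jL_{(S_j)}\subseteq O\qquad\text{and}\qquad p^0_jD\subseteq X_{S_j}\ \text{ for all } j.$$
For $\bar g\in P_0$, each $p_j$ agrees with $p_j^0$ on $D$. Hence the coset $Q=w(\bar g,\bar l)H_{(D)}$ does not depend on $\bar g\in P_0$. Moreover, $V_j=p_j^{-1}\rho(L_{(S_j)})p_j$ is anchored at $C_j=p_j^{-1}X_{S_j}\supseteq D$.

\step{2} The set $P$ of those $\bar g\in P_0$ for which $C_1\perp_D C_2$, $C_3\perp_D C_4$ and $C_6\perp_D C_5$ is open and non-empty.

\noindent Applying $p_{j+1}$, we see that $C_j\perp_D C_{j+1}$ is equivalent to
$$g_j\rho(l_j)X_{S_j}\perp_{p^0_{j+1}D}X_{S_{j+1}}.$$
This is an open condition on $g_j$ alone. By (I3), it holds for $g_j=tg_j^0$ with a suitable $t\in H$ fixing $p^0_{j+1}D$ pointwise. The reversed condition for $j=5$ is arranged in the same way, by moving $X_{S_6}$ with (I3) and taking for $t$ the inverse of the element obtained.

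\smallskip
Let $\bar g\in P$ and $x\in Q$. Apply Lemma~\ref{dense} with a large $B$, and then $(*)_1$. We obtain $l'_j\in l_jL_{(S_j)}$ and $t_j\in H_{(p_{j+1}B)}$ such that $w(\bar g',\bar l')$ is as close to $x$ as we like. As $B$ grows, $\bar g'$ tends to $\bar g$, and in particular $(\bar g',\bar l')\in O$. So $\mu(O)$ is dense in the non-empty open set $P\times Q$.
\end{proof}

\begin{proposition}\label{small} Let $W\subseteq G$ be a subgroup of index less than $2^{\aleph_0}$, or the preimage of a neighbourhood of $1$ under a homomorphism $\pi$ from $G$ to a separable topological group. Then $G_{(C)}\subseteq W$ for some closed set $C$.
\end{proposition}

\begin{proof} Suppose not. Take an increasing cofinal sequence of closed sets $C_k$, and elements $x_k\in G_{(C_k)}\setminus W$. Form $H$ with $\Lambda_0=\{x_k:k<\omega\}$, so that $x_k\to1$ in $H$. Let $\bar g$ be as in Proposition~\ref{nonmeagre}, and put $\varphi(\bar l)=w(\bar g,\bar l)$.

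In the first case, $L$ acts through $\rho$ on $G/W$ with open stabilizers, by Fact~\ref{fact_L}(1). So $\bar l\mapsto\varphi(\bar l)W$ is locally constant. In the second case, $\pi\rho$ is continuous by Fact~\ref{fact_L}(2), and so $\pi\varphi$ is continuous. In both cases $L^6$ is covered by countably many open sets $O$ with $\varphi(O)^{-1}\varphi(O)\subseteq W$.

For one of these $O$, the analytic set $\varphi(O)$ is non-meagre in $H$. By Pettis's theorem \cite[9.9]{kechris}, $\varphi(O)^{-1}\varphi(O)$ is a neighbourhood of $1$ in $H$. Hence $x_k\in W$ for large $k$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{almost_sip}] Combine Propositions~\ref{framed} and~\ref{small}. If finitely many elements were named, apply them to the stabilizer of these elements, and add the elements to $A$. For a generic expansion we obtain the stabilizer of a closed set of the unordered structure, and this set is contained in the corresponding closed set of the expansion.
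\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_sip}] By Lemma~\ref{examples}, all the structures listed are in $\Kind$, and those in (2) are $G$-finite. The stabilizers given by Theorem~\ref{almost_sip} are therefore open in cases (1) and (2). They are open in case (3) because the closed set comes from the unordered structure.

The generic tournament is simple. Each type over a finite set $F$ has a unique extension, over any larger finite set, in which the new points dominate all parameters outside $F$. So the argument of Lemma~\ref{examples} gives $\acl^{\eq}(F)=\dcl^{\eq}(F)$. The examples in (3) are generic expansions of the random graph, the Henson graphs and a pure set. For these, free amalgamation is a stationary independence relation.
\end{proof}

\section{Reconstruction}

In this section we prove Theorem~\ref{main}. We first recover the topology, and then the action. For a point $a$, we write $G_a$ for $G_{(\{a\})}$.

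\begin{proposition}\label{continuity} Let $M\in\Kind$, and let $N$ be a countable $\aleph_0$-categorical structure with no algebraicity. Then every isomorphism $\pi:\Aut(M)\to\Aut(N)$ is continuous.
\end{proposition}

\begin{proof} Put $G=\Aut(M)$ and $G'=\Aut(N)$, and let $b\in N$. We must show that $\pi^{-1}(G'_b)$ is open. By Theorem~\ref{almost_sip} it contains $G_{(C)}$, where $C=\acl^{\eq}(F)$ for some finite $F\subseteq M$. Let $Y$ be the set of points of $N$ fixed by $\pi(G_{(C)})$, so that $b\in Y$. Since $G_{(F)}$ normalizes $G_{(C)}$, we have $\pi(G_{(F)})\leq G'_{\{Y\}}$.

\step{1} $Y$ is finite.

\noindent The subgroup $G'_{\{Y\}}$ is closed and has countable index, so it is open. Hence $Y$ is definable in $N$ over a finite set. Suppose that $Y$ is infinite. Name this finite set, add Skolem functions, and take the hull of a non-constant indiscernible sequence in $Y$ indexed by $\Q$. By $\aleph_0$-categoricity we obtain a homomorphism $\theta:L\to G'$ and distinct points $y_q\in Y$, for $q\in\Q$, with $\theta(l)y_q=y_{lq}$.

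Let $L$ act on $M$ through $\pi^{-1}\theta$. By Fact~\ref{fact_L}(1), some $L_{(S)}$ fixes $F$ pointwise. It then has finite orbits on $C$. Having no proper subgroup of finite index, it fixes $C$ pointwise. So $\theta(L_{(S)})$ fixes $Y$ pointwise, although it moves $y_q$ for $q\notin S$. This proves $(*)_1$.

\smallskip
All orbits of $G'_b$ on $N\setminus\{b\}$ are infinite. By Neumann's separation lemma there is $g\in G$ with $\pi(g)Y\cap Y=\{b\}$. The image under $\pi$ of the open subgroup $G_{(F\cup gF)}$ preserves both $Y$ and $\pi(g)Y$. It therefore fixes $b$.
\end{proof}

For $\aleph_0$-categorical structures, the first half of the next proposition goes back to Rubin \cite{rubin}; see also \cite{NP}.

\begin{proposition}\label{spatial} Let $M$ and $N$ be countably infinite structures, and let $\pi:\Aut(M)\to\Aut(N)$ be an isomorphism of topological groups. If both structures have no algebraicity, or both satisfy the conditions imposed on both in Theorem~\ref{main}(3), then $\pi$ is spatial.
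\end{proposition}

\begin{proof} Let $G=\Aut(M)$ act on $N$ through $\pi$. We need a $G$-equivariant bijection $M\to N$. Suppose first that there is no algebraicity.

\step{1} For every $b\in N$ there is $a\in M$ such that the orbit $G_ab$ is finite.

\noindent Choose a finite $F\subseteq M$ with $G_{(F)}\leq G_b$. For each $a\in F$, choose a finite $E_a\subseteq N$ with $G_{(E_a)}\leq G_a$. If $G_ab$ is infinite, we can translate $E_a$ by an element of $G_a$ so that $b\notin E_a$. If this could be done for every $a\in F$, then the pointwise stabilizer of $\bigcup_{a\in F}E_a$ would fix the point $b$ outside this set. That is impossible in $N$, which proves $(*)_1$.

\smallskip
For such $b$ and $a$, the same argument gives $b'\in N$ with $G_{b'}a$ finite. Then $G_{b'}b$ is finite, so $b'=b$. Thus $G_a$ and $G_b$ are commensurable. In the same way, every point of $M$ has such a partner in $N$. Distinct points of one structure never have commensurable stabilizers. So commensurability of stabilizers defines an equivariant bijection.

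Now assume the conditions of Theorem~\ref{main}(3). Distinct points have distinct stabilizers, so it suffices to prove the following for $M$, the proof for $N$ being identical.

\step{2} The point stabilizers are exactly the maximal proper open subgroups that have no proper open subgroup of finite index.

\noindent Since $\acl(\emptyset)=\emptyset$, each $G_a$ is proper. Let $U$ be open, with $G_{(F)}\leq U\leq G_{\{F\}}$ and $F$ finite. If $U\cap G_a$ has finite index in $G_a$, then $F\subseteq\acl(\{a\})=\{a\}$, so $U$ is $G_a$ or $G$. Hence $G_a$ has both properties.

Conversely, suppose that $U$ has both properties. As $G_{(F)}$ has finite index in $U$, we get $U=G_{(F)}$, and $F\neq\emptyset$. By maximality, $U=G_a$ for any $a\in F$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}] Let $\pi:\Aut(M)\to\Aut(N)$ be an isomorphism. In case (1) it is continuous by Proposition~\ref{continuity}. In cases (2) and (3) it is continuous because preimages of point stabilizers have countable index and $M$ has the SIP. By the open mapping theorem for Polish groups, $\pi$ is a homeomorphism. Now apply Proposition~\ref{spatial}.
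\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_bidef}] In a countable $\aleph_0$-categorical structure, the $\emptyset$-definable relations are exactly those invariant under the automorphism group. So a bijection witnesses bi-definability if and only if it conjugates $\Aut(M)$ onto $\Aut(N)$. The result follows from Theorem~\ref{main}(1).
\end{proof}

\end{document}
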